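\documentclass[12pt]{amsart}

\usepackage{amsfonts, amssymb}

\def\rk{\operatorname{rk}}
\def\tr{\operatorname{tr}}
\def\ii{{\rm i}}
\def\cut{{\rm cut}}
\def\orb{{\rm orb}}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\cA{{\mathcal A}}
\def\cH{{\mathcal H}}
\def\cN{{\mathcal N}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\title[The Singer conjecture for cubical and Haken manifolds]{
Cutting along walls and $L^2$-Betti numbers: the Singer conjecture
for cubical and Haken manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that $L^2$-Betti numbers cannot decrease when a simply connected complex
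is cut along walls and the walls are turned into mirrors. Together with the recent
vanishing theorem for right-angled Coxeter groups, this proves the Singer conjecture
for nonpositively curved cubical manifolds and for Haken manifolds of any dimension.
\end{abstract}

\maketitle

\section{Introduction}

The Singer conjecture says that the $L^2$-Betti numbers $b_k^{(2)}(M)$ of a closed
aspherical manifold $M$ of dimension $n$ vanish for $k\neq n/2$. The alternating sum
of these numbers is the Euler characteristic. The conjecture therefore explains the
older prediction of Hopf, Chern and Thurston that $(-1)^{n/2}\chi(M)\geq 0$ for even $n$.
It is known for locally symmetric spaces, for K\"ahler hyperbolic manifolds and, by
geometrization, in dimension three, see \cite[Chapter 11]{Luck}. It is open in general.

\medskip

There are two large classes of aspherical manifolds whose Euler characteristic is a
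sum of local terms of a simple kind. The first consists of the manifolds that carry a
nonpositively curved cubical structure. Charney and Davis \cite{CD} wrote $\chi(M)$
as a sum over the vertices. The term of a vertex is the Euler characteristic of the
right-angled Coxeter group $W_L$ defined by its link $L$. The second class consists of
the Haken manifolds of Foozwell and Rubinstein \cite{FR}, which can be cut into cells
along a sequence of essential hypersurfaces. Here Davis and Edmonds \cite{DE} found a
formula of the same shape, with one Coxeter group for each final cell. These formulas
reduce the sign conjecture for both classes to Coxeter groups, but they give no
information on the individual $L^2$-Betti numbers.

\medskip

Davis and Okun \cite{DO} proved the Singer conjecture for right-angled Coxeter groups
in dimension at most four, and Okun and Schreve \cite{OS} proved it for Haken manifolds
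in the same range. Choi \cite{Choi} has recently settled the case of right-angled
Coxeter groups in all dimensions. Adiprasito and Hakavuori \cite{AH} gave another
proof, which covers all manifolds whose fundamental group is virtually residually
torsion-free nilpotent. This includes the cubical manifolds that are virtually special
in the sense of \cite{HW}. However, nonpositive curvature alone does not provide any
finite covers. The fundamental group of a compact nonpositively curved cube complex
can even be simple \cite{BM}. In this paper we treat both classes of manifolds with no
assumption on the fundamental group.

\medskip

\noindent{\bf Theorem I (=\ref{singer.cube} and \ref{singer.haken})}.
Let $M$ be a closed $n$-manifold which either has a nonpositively curved cubical
structure or is Haken. Then $b_k^{(2)}(M)=0$ for all $k\neq n/2$.

\medskip

We use Choi's theorem as an input, and our contribution is the passage from local to
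global. To state it, let a group $G$ act properly and cocompactly on a complex $Y$,
and put
$$
P(Y;G)=\sum_k b_k^{(2)}(Y;G)z^k.
$$
We write $P\preceq Q$ if $Q-P$ is the product of $1+z$ and a polynomial with
nonnegative coefficients. This is the relation expressed by the strong Morse
inequalities, and it implies $P\leq Q$ coefficientwise. Suppose that $G$ preserves a
system of walls in $Y$, such as the hyperplanes of a cube complex or the lifts of a
hypersurface. The walls generate a right-angled Coxeter group $W$. If we cut $Y$ along
the walls and reflect the pieces in them, we get a new complex $\widehat Y$ with an
action of $W\rtimes G$.

\medskip

\noindent{\bf Theorem II (=\ref{main})}.
If $Y$ is simply connected, then
$$
P(Y;G)\preceq P(\widehat Y;W\rtimes G).
$$

\medskip

For a compact nonpositively curved cube complex $X$ with vertex links $L_v$, which
need not be a manifold, this gives
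\begin{equation}\tag{$*$}
b_k^{(2)}(X)\leq \sum_v b_k^{(2)}(W_{L_v}).
\end{equation}
Thus the formula of Charney and Davis is the value at $z=-1$ of a comparison that
holds in every degree.

\medskip

The proof joins the boundary maps of $Y$ and of $\widehat Y$ by a linear pencil of
operators with coefficients in the von Neumann algebra of $W$. On the imaginary axis
of the pencil the coefficients form a unitary local system, and the rank is that of
the boundary map of $Y$. Hence this rank is the generic one, and the rank at the point
that corresponds to $\widehat Y$ cannot exceed it. Several ingredients have been used
before. The complex $\widehat Y$ comes from the reflection group trick of Davis
\cite{Davis}, and the Coxeter group generated by hyperplanes is central to the work of
Haglund and Wise \cite{HW}. Deformations which localize a tree or a cube complex are
familiar in operator $K$-theory \cite{JV,BGH}, and paths of unitaries in a free
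product are used in \cite{IPP}. Our argument can also be viewed as a noncommutative
version of Bestvina--Brady Morse theory \cite{BB} with randomly oriented walls, as
in \cite{JW}.

\medskip

Here is the plan of the paper. In Section \ref{sec:walls} we construct $\widehat Y$
and write down its boundary map. Section \ref{sec:rank} contains the facts on
von Neumann rank that we need. The pencil is introduced in Section \ref{sec:pencil},
where we prove Theorem II. Sections \ref{sec:cube} and \ref{sec:haken} apply it to
cube complexes and to Haken manifolds.

\section{Walls and reflections}\label{sec:walls}

This section sets up the geometric side of the argument. It ends with a small example
which we will follow through the proof.

\medskip

Let $G$ be a countable group. By a \emph{$G$-complex} we mean a locally finite complex
$Y$ of convex polytopes, glued by affine isomorphisms of faces, in which every closed
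cell is embedded. The group acts by automorphisms that are affine on cells, with finite
cell stabilizers $G_c$ and finitely many orbits of cells. The complex may be
disconnected. We orient the cells arbitrarily and denote by $[c:f]=\pm1$ the incidence
number of a cell $c$ and its facet $f$.

\begin{definition}\label{def:wall}
A \emph{wall} $H$ of $Y$ is a partition of the vertices into two nonempty sets $h$ and
$h^*$, called its \emph{sides}, with the following property. Every cell $c$ with
vertices on both sides is affinely isomorphic to a prism $c'\times[0,1]$, so that
$c'\times\{0\}$ has its vertices in $h$ and $c'\times\{1\}$ has its vertices in $h^*$.
We then say that $H$ \emph{crosses} $c$, and we call $c'\times\{\frac12\}$ the
\emph{slice} of $H$ in $c$. A \emph{wall system} is a $G$-invariant set $\cH$ of walls
such that no edge is crossed by two of them.\footnote{An element of $G$ may exchange
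the sides of a wall, and a wall may meet its own translates.}
\end{definition}

From now on we fix a wall system, and all walls belong to it. We denote by $m(c)$ the
number of walls that cross $c$.

\begin{lemma}\label{product}
Let $H_1,\ldots,H_m$ be the walls that cross $c$. Then $c$ is affinely isomorphic to a
product $c_0\times[0,1]^m$ in which the slice of $H_i$ is given by $x_i=\frac12$.
\end{lemma}

\begin{proof}
Use $H_m$ to write $c=c'\times[0,1]$. No other wall crosses a vertical edge of this
prism. Hence the other walls cross $c'$, and the partitions that they induce on the
vertices of $c$ are pulled back from $c'$. We conclude by induction on $m$.
\end{proof}

The facets of $c$ are thus of two kinds. A facet $f$ given by $x_i=0$ or $x_i=1$ will
be called an \emph{end} of $c$. Then $H_i$ is the only wall that crosses $c$ but not
$f$, and we denote by $h(f,c)$ the side of $H_i$ that contains $f$. Every other facet
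is crossed by the same walls as $c$.

\medskip

The slices divide $c$ into $2^{m(c)}$ closed \emph{boxes}. We denote them by
$(c,\varepsilon)$, where $\varepsilon$ selects a side of each wall that crosses $c$.
If a face $f$ of $c$ meets the box $(c,\varepsilon)$, then the intersection is a box
of $f$, which we denote by $(f,\varepsilon)$.

\begin{definition}\label{def:hat}
Let $Y^\cut$ be obtained from the disjoint union of all boxes by identifying each such
$(f,\varepsilon)$ with the corresponding face of $(c,\varepsilon)$. The \emph{mirror}
of a wall $H$ is the set of points of $Y^\cut$ that lie over the slices of $H$. Let $W$
be the group generated by involutions $s_H$, $H\in\cH$, subject to the relations
$s_Hs_{H'}=s_{H'}s_H$ whenever $H$ and $H'$ cross a common cell. We define
$$
\widehat Y=(Y^\cut\times W)/\sim,
$$
where the equivalence is generated by $(y,w)\sim(y,s_Hw)$ for $y$ in the mirror of $H$.
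\end{definition}

The group $W$ is a right-angled Coxeter group, usually with infinitely many
generators. We will often use the standard fact that a subset of the generators of a
Coxeter group generates the Coxeter group with the induced presentation. In particular,
the walls that cross $c$ generate a subgroup $W_c\cong(\ZZ/2)^{m(c)}$.

\medskip

The group $G$ acts on $W$ by $g(s_H)=s_{gH}$. The group $\widehat G=W\rtimes G$ acts
on $\widehat Y$ by
$$
w'\cdot(y,w)=(y,ww'^{-1}),\qquad g\cdot(y,w)=(gy,g(w)).
$$

\begin{proposition}\label{cells}
The space $\widehat Y$ is a $\widehat G$-complex whose cells are the unions
$$
[c,\varepsilon,w]=\bigcup_{x\in W_c}(c,\varepsilon)\times\{xw\}.
$$
The $\widehat G$-orbits of cells correspond to the $G$-orbits of boxes, and the
stabilizer of $[c,\varepsilon,w]$ has order $2^{m(c)}|G_{c,\varepsilon}|$, where
$G_{c,\varepsilon}$ is the stabilizer of the box. Orient $[c,\varepsilon,w]$ so that
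it agrees with $c$ on $(c,\varepsilon)\times\{w\}$. Then
$[c,\varepsilon,s_Hw]=-[c,\varepsilon,w]$ if $H$ crosses $c$, and
\begin{equation}\label{hatboundary}
\begin{aligned}
\partial[c,\varepsilon,w]={}&\sum_{f~{\rm not~an~end}}[c:f]\,[f,\varepsilon,w]\\
&+\sum_{f~{\rm an~end}}[c:f]\,\big([f,\varepsilon,w]-[f,\varepsilon,s_{H}w]\big).
\end{aligned}
\end{equation}
Both sums are over the facets $f$ of $c$ that meet $(c,\varepsilon)$, and $H$ is the
wall that crosses $c$ but not $f$.
\end{proposition}

\begin{proof}
By Lemma \ref{product}, the box $(c,\varepsilon)$ is a copy of
$c_0\times[0,\frac12]^m$, and it meets the mirrors exactly in the faces $x_i=\frac12$.
The $2^m$ copies of it indexed by the coset $W_cw$ are glued by reflections in these
faces, so they form a copy of $c_0\times[0,1]^m$. Neighboring copies have opposite
orientations in it. A facet $f_0\times[0,1]^m$ of this polytope is a cell
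$[f,\varepsilon,w]$ where $f$ is not an end. The facets $x_i=0$ and $x_i=1$ are
$[f,\varepsilon,w]$ and its reflection $[f,\varepsilon,s_{H_i}w]$, where $f$ is the end
on the side of $H_i$ selected by $\varepsilon$. This gives the cell structure and
\eqref{hatboundary}. The stabilizer of $[c,\varepsilon,1]$ is
$W_c\rtimes G_{c,\varepsilon}$.
\end{proof}

\begin{remark}\label{components}
Let $K$ be a connected component of $Y^\cut$ with stabilizer $G_K$. Let $W_K$ be the
subgroup of $W$ generated by the walls whose mirrors meet $K$. Then
$\widehat K=(K\times W_K)/\sim$ is a connected component of $\widehat Y$, with
stabilizer $W_K\rtimes G_K$. This identifies the $G$-orbits of components of $Y^\cut$
with the $\widehat G$-orbits of components of $\widehat Y$.
\end{remark}

\begin{example}\label{tripod}
Let $G$ be trivial, and let $Y$ be the tripod with edges $e_1,e_2,e_3$ that go from a
vertex $o$ to vertices $v_1,v_2,v_3$. Each edge is crossed by one wall, and
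$W=\ZZ/2*\ZZ/2*\ZZ/2$. The space $Y^\cut$ consists of a smaller tripod and three
segments. For the tripod, $\widehat K$ is the trivalent tree with its action of $W$.
For each of the segments, $\widehat K$ is an edge with a reflection.
\end{example}

\section{Ranks of operators}\label{sec:rank}

In this section we recall how $L^2$-Betti numbers are computed by traces, see
\cite{Luck}. We then introduce the operator algebra in which our deformation takes
place, and we study the rank along a pencil in it.

\medskip

Let $C(Y)=\bigoplus_kC_k(Y)$ be the complex Hilbert space in which the oriented cells
of $Y$ form an orthonormal basis. For a bounded $G$-equivariant operator $T$ on it, put
\begin{equation}\label{Gtrace}
\tr_G T=\sum_{c~{\rm mod}~G}\frac{\langle Tc,c\rangle}{|G_c|}.
\end{equation}
Let $n_k(Y)$ be the trace of the orthogonal projection onto $C_k(Y)$. Let $r_k(Y)$ be
the trace of the orthogonal projection onto the closure of $\partial C_k(Y)$. Then
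\begin{equation}\label{betti}
b_k^{(2)}(Y;G)=n_k(Y)-r_k(Y)-r_{k+1}(Y).
\end{equation}
These numbers do not depend on the cell structure. If $Y$ is contractible, they depend
on $G$ only, and we write $b_k^{(2)}(G)$ and $P(G)$. The $L^2$-Betti numbers of a
compact space are those of its universal cover. Passing to a subgroup of finite index
multiplies them by the index.

\medskip

The above projections preserve the chains of each connected component. In the notation
of Remark \ref{components}, we therefore have
\begin{equation}\label{sum}
P(\widehat Y;\widehat G)=\sum_{K~{\rm mod}~G}P(\widehat K;W_K\rtimes G_K).
\end{equation}

\medskip

We now add coefficients. Let $\ell^2(W)$ be the Hilbert space with orthonormal basis
$\delta_w$, $w\in W$, and let $\lambda$ be the left regular representation on it. Let
$\cN(W)$ be the von Neumann algebra generated by $\lambda(W)$, with its faithful trace
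$\tau(x)=\langle x\delta_1,\delta_1\rangle$. Choose a positive side for each wall. For
a side $h$ of a wall $H$ define
$$
\sigma_h=\left\{\begin{array}{rl}
\lambda(s_H),&h{\rm~is~positive},\\
-\lambda(s_H),&h{\rm~is~negative}.
\end{array}\right.
$$
These are self-adjoint involutions with $\sigma_{h^*}=-\sigma_h$. Two of them commute
if their walls cross a common cell.

\medskip

For $g\in G$, let $\chi_g:W\to\{\pm1\}$ be the homomorphism such that $\chi_g(s_H)=-1$
exactly when $g$ sends the positive side of $H$ to the negative side of $gH$. The
unitary operator $u_g\delta_w=\chi_g(w)\delta_{g(w)}$ satisfies
\begin{equation}\label{ug}
u_g\delta_1=\delta_1,\qquad u_g\sigma_hu_g^{-1}=\sigma_{gh}.
\end{equation}

\begin{definition}
We view a bounded operator $T$ on $C(Y)\otimes\ell^2(W)$ as a matrix $(T_{c'c})$ of
operators on $\ell^2(W)$, indexed by pairs of cells. Let $\cA$ be the von Neumann
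algebra of all $T$ that have entries in $\cN(W)$ and commute with $g\otimes u_g$ for
all $g\in G$. For $T\in\cA$ put
$$
\tr T=\sum_{c~{\rm mod}~G}\frac{\tau(T_{cc})}{|G_c|}.
$$
\end{definition}

\begin{proposition}
The function $\tr$ is a faithful normal finite trace on $\cA$.
\end{proposition}

\begin{proof}
For $T\in\cA$ we have $T_{gc',gc}=\pm u_gT_{c'c}u_g^{-1}$, with the plus sign if
$c'=c$. By \eqref{ug}, th numbers $\tau(T_{cc})$ and $\|T_{c'c}\delta_1\|$ depend only
on the orbits of $c$ and of $(c',c)$. Thus $\tr$ is well defined. It is a finite
positive combination of vector states, so it is positive and normal. Grouping the
pairs of cells into orbits gives
$$
\tr(T^*T)=\sum_{c~{\rm mod}~G}\frac1{|G_c|}\sum_{c'}\|T_{c'c}\delta_1\|^2
=\sum_{(c',c)~{\rm mod}~G}\frac{\|T_{c'c}\delta_1\|^2}{|G_{c'}\cap G_c|}.
$$
For $x\in\cN(W)$ we have $\|x^*\delta_1\|=\|x\delta_1\|$, and this vanishes only for
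$x=0$. Hence $\tr(T^*T)=\tr(TT^*)$, and this vanishes only for $T=0$.
\end{proof}

The \emph{rank} $\rk T$ of $T\in\cA$ is the trace of the orthogonal projection onto the
closure of the image of $T$. As in any finite von Neumann algebra, $\tr 1-\rk T$ is the
trace of the projection onto $\ker T$, and $\rk(STS')\leq \rk T$ for $S,S'\in\cA$.

\medskip

The next lemma says that the rank at a special point of a pencil is at most the generic
rank. Statements of this kind are well known, see for example \cite{JZ}. We include a
short proof.

\begin{lemma}\label{generic}
Let $S,T\in\cA$, and let $Z\subseteq\CC$ be an infinite set. Then
$$
\rk S\leq\sup_{t\in Z}\rk(S+tT).
$$
\end{lemma}

\begin{proof}
Fix $\eta>0$, and let $p$ be the spectral projection of $S^*S$ for $[\eta,\infty)$. Put
$R=\varphi(S^*S)S^*$, where $\varphi(x)=1/x$ for $x\geq\eta$ and $\varphi(x)=0$
otherwise. Then $RS=p$ and $pR=R$. Thus
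$$
R(S+tT)p=p+tB,\qquad B=RTp=pBp.
$$
Let $e_t\leq p$ be the projection onto $\ker(1+tB)$. We get
\begin{equation}\label{lower}
\rk(S+tT)\geq\rk(p+tB)=\tr p-\tr e_t.
\end{equation}

\medskip

Let $t_1,\ldots,t_l$ be distinct nonzero elements of $Z$. The operator
$\prod_{i<j}(1+t_iB)$ vanishes on the image of $e_{t_1}\vee\cdots\vee e_{t_{j-1}}$, and
it acts by a nonzero scalar on the image of $e_{t_j}$. So these two images intersect
trivially. The identity $\tr(e\vee e')+\tr(e\wedge e')=\tr e+\tr e'$ now gives
$$
\sum_{j=1}^l\tr e_{t_j}=\tr(e_{t_1}\vee\cdots\vee e_{t_l})\leq\tr 1.
$$
Since $l$ is arbitrary, we have $\inf_{t\in Z}\tr e_t=0$. By \eqref{lower}, the supremum
in the lemma is at least $\tr p$. Finally, $\tr p$ tends to $\rk S$ as $\eta\to0$,
because the trace is normal.
\end{proof}

\section{A pencil of boundary maps}\label{sec:pencil}

We now deform the boundary map of $Y$ into that of $\widehat Y$ and prove Theorem II.

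\begin{definition}\label{def:pencil}
For $a,b\in\CC$, define the operator $\partial_{a,b}$ on $C(Y)\otimes\ell^2(W)$ by
$$
\partial_{a,b}(c\otimes\xi)=\sum_{f~{\rm not~an~end}}[c:f]\,f\otimes\xi
+\sum_{f~{\rm an~end}}[c:f]\,f\otimes(a+b\,\sigma_{h(f,c)})\xi,
$$
where $f$ runs over the facets of $c$. Let $\rho_k(a,b)$ be the rank of the operator
that agrees with $\partial_{a,b}$ on $C_k(Y)\otimes\ell^2(W)$ and vanishes in the other
degrees.
\end{definition}

The operator $\partial_{a,b}$ is bounded, since the number of cells incident to a given
cell is bounded. It lies in $\cA$ by \eqref{ug}. For $t\neq0$, the operator
$\Lambda(c\otimes\xi)=t^{m(c)}c\otimes\xi$ is an invertible element of $\cA$, and
$\partial_{ta,tb}=\Lambda^{-1}\partial_{a,b}\Lambda$. Therefore,
\begin{equation}\label{scale}
\rho_k(ta,tb)=\rho_k(a,b).
\end{equation}

\medskip

We first calculate the rank at the points where the coefficients are unitary.

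\begin{proposition}\label{unitary}
If $Y$ is simply connected, then $\rho_k(\cos\theta,\ii\sin\theta)=r_k(Y)$ for all real
$\theta$.
\end{proposition}

\begin{proof}
The elements $v_h=\cos\theta+\ii\sin\theta\,\sigma_h$ of $\cN(W)$ are unitary. For any
face $f$ of a cell $c$, let $v(f,c)$ be the product of the $v_h$ over the walls that
cross $c$ but not $f$, where $h$ is the side that contains $f$. All walls involved cross
$c$, so the factors commute. For the same reason,
$$
v(e,f)\,v(f,c)=v(e,c)\qquad{\rm for~}e\subseteq f\subseteq c.
$$
In other words, $v$ is a $1$-cocycle on the barycentric subdivision of $Y$ with values
in the unitary group of $\cN(W)$. Since $Y$ is simply connected, there are unitary
elements $U_c\in\cN(W)$ such that $v(f,c)=U_f^{-1}U_c$.

\medskip

Define a unitary operator by $U(c\otimes\xi)=c\otimes U_c\xi$. Then
$$
\partial_{\cos\theta,\ii\sin\theta}=U^{-1}(\partial\otimes1)U.
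$$
In general $U$ does not lie in $\cA$, but this does no harm. Indeed, let $\Pi$ be the
projection onto the closure of $\partial C_k(Y)$. The rank that we want is the trace of
$U^{-1}(\Pi\otimes1)U$, which lies in $\cA$ because it is the range projection of an
element of $\cA$. Its diagonal entries are
$$
U_c^{-1}\langle\Pi c,c\rangle U_c=\langle\Pi c,c\rangle,
$$
so its trace is $\tr_G\Pi=r_k(Y)$.
\end{proof}

At the point $a=b$ the coefficients degenerate into multiples of projections. This has
the effect of cutting $Y$.

\begin{proposition}\label{special}
We have $\rho_k(\frac1{\sqrt2},\frac1{\sqrt2})=r_k(\widehat Y)$ and
$n_k(Y)=n_k(\widehat Y)$, where the invariants of $\widehat Y$ are taken with respect to
$\widehat G$.
\end{proposition}

\begin{proof}
For a cell $c$ and a box $(c,\varepsilon)$ consider the projections
$$
q_c=\prod_{H~{\rm crosses}~c}\frac{1-\lambda(s_H)}2,\qquad
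p_{c,\varepsilon}=\prod_{h\in\varepsilon}\frac{1+\sigma_h}2.
$$
For fixed $c$, the projections $p_{c,\varepsilon}$ are mutually orthogonal and add up
to $1$. The vectors $2^{m(c)/2}q_c\delta_w$, with one $w$ from each coset $W_cw$, form
an orthonormal basis of the image of $q_c$.

\medskip

A box $(c,\varepsilon)$ singles out a side of every wall. For a wall that crosses $c$
it is the side selected by $\varepsilon$, and for any other wall it is the side that
contains $c$. Let $\chi_{c,\varepsilon}:W\to\{\pm1\}$ be the homomorphism that equals
$-1$ on $s_H$ exactly when this side of $H$ is positive. We use the same symbol for the
operator of multiplication by this function on $\ell^2(W)$. It fixes $\delta_1$, and it
conjugates $-\lambda(s_H)$ to $\sigma_h$, where $h$ is the side that has been singled
out. Thus
$$
\chi_{c,\varepsilon}\,q_c=p_{c,\varepsilon}\,\chi_{c,\varepsilon}.
$$
Note also that $\chi_{f,\varepsilon}=\chi_{c,\varepsilon}$ if $f$ is a face of $c$ that
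meets the box.

\medskip

It follows that the formula
$$
\Theta[c,\varepsilon,w]=c\otimes 2^{m(c)/2}\chi_{c,\varepsilon}\,q_c\delta_w
$$
defines a unitary isomorphism $\Theta:C(\widehat Y)\to C(Y)\otimes\ell^2(W)$. It is
compatible with the orientations of Proposition \ref{cells}, because
$q_c\delta_{s_Hw}=-q_c\delta_w$ when $H$ crosses $c$. We claim that
\begin{equation}\label{intertwine}
\Theta\,\partial=\partial_{\frac1{\sqrt2},\frac1{\sqrt2}}\,\Theta.
\end{equation}
Write $\Theta[c,\varepsilon,w]=c\otimes\xi$. We apply both sides to $[c,\varepsilon,w]$
and compare the coefficients of $[c:f]f$ with the help of \eqref{hatboundary}.
\begin{itemize}
\item If $f$ is not an end, then $q_f=q_c$, and both coefficients equal $\xi$.

\item If $f$ is an end that does not meet the box, then $\sigma_{h(f,c)}\xi=-\xi$, and
both coefficients vanish.

\item If $f$ is an end that meets the box, then $\sigma_{h(f,c)}\xi=\xi$, so the
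coefficient on the right is $\sqrt2\,\xi$. On the left we have $m(f)=m(c)-1$ and
$q_f(\delta_w-\delta_{s_Hw})=2q_c\delta_w$, which also gives $\sqrt2\,\xi$.
\end{itemize}

\medskip

It remains to compare the traces. Let $T\in\cA$ be such that $\Theta^{-1}T\Theta$ is
$\widehat G$-equivariant. We have
$\Theta[c,\varepsilon,1]=c\otimes2^{m(c)/2}p_{c,\varepsilon}\delta_1$. By
\eqref{Gtrace} and Proposition \ref{cells},
$$
\begin{aligned}
\tr_{\widehat G}(\Theta^{-1}T\Theta)
&=\sum_{(c,\varepsilon)~{\rm mod}~G}
\frac{2^{m(c)}\,\tau(p_{c,\varepsilon}T_{cc}\,p_{c,\varepsilon})}
{2^{m(c)}\,|G_{c,\varepsilon}|}\\
&=\sum_{c~{\rm mod}~G}\frac1{|G_c|}\sum_\varepsilon\tau(p_{c,\varepsilon}T_{cc})=\tr T.
\end{aligned}
$$
The projection onto $C_k(Y)\otimes\ell^2(W)$ gives the statement about $n_k$. In view
of \eqref{intertwine}, the range projection that defines $\rho_k$ gives the statement
about $r_k$.
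\end{proof}

\begin{theorem}\label{main}
Let $Y$ be a simply connected $G$-complex with a wall system. Then
$$
P(Y;G)\preceq P(\widehat Y;W\rtimes G)=\sum_{K~{\rm mod}~G}P(\widehat K;W_K\rtimes G_K),
$$
where $K$ runs over the connected components of $Y^\cut$.
\end{theorem}

\begin{proof}
The operators $\partial_{1,t}=\partial_{1,1}+(t-1)(\partial_{1,1}-\partial_{1,0})$ form
a pencil. By \eqref{scale} and Proposition \ref{unitary}, we have $\rho_k(1,t)=r_k(Y)$
for all purely imaginary $t$. By \eqref{scale} and Proposition \ref{special}, we have
$\rho_k(1,1)=r_k(\widehat Y)$. Lemma \ref{generic} shows that
$$
d_k=r_k(Y)-r_k(\widehat Y)\geq0.
$$
Since $n_k(Y)=n_k(\widehat Y)$ and $d_0=0$, the formula \eqref{betti} gives
$$
P(\widehat Y;\widehat G)-P(Y;G)=\sum_{k\geq0}(d_k+d_{k+1})z^k
=(1+z)\sum_{k\geq0}d_{k+1}z^k.
$$
The equality in the statement is \eqref{sum}.
\end{proof}

\begin{example}
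We return to the tripod of Example \ref{tripod}. Let $\sigma_i$ be the involution that
corresponds to the side $\{v_i\}$. The pencil is
$$
\partial_{1,t}(e_i\otimes\xi)=v_i\otimes(1+t\sigma_i)\xi-o\otimes(1-t\sigma_i)\xi.
$$
For $t\neq\pm1$ it is injective on $1$-chains, so its rank is $3$. The trivalent tree
has $P=\frac12z$, and each of the three reflected segments has $P=\frac12$. Hence
$$
P(\widehat Y;W)=\frac32+\frac12z=P(Y;1)+\frac12(1+z),
$$
and the rank drops to $\frac52$ at $t=1$. In particular, the inequality can be strict.
\end{example}

\section{Cube complexes}\label{sec:cube}

In this section the walls are the hyperplanes of a CAT(0) cube complex. We begin with
the definitions and the vanishing theorem that will be used here and in the next
section.

\medskip

Let $L$ be a finite flag simplicial complex. The group $W_L$ is generated by one
involution for each vertex of $L$, and two generators commute when the vertices are
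adjacent. The \emph{cubical cone} on $L$ is the union of the cubes $[0,\frac12]^\sigma$
over all simplices $\sigma$ of $L$, including the empty one. It has a mirror
$x_s=\frac12$ for each vertex $s$. Reflecting the cone in these mirrors produces the
\emph{Davis complex}, which is a contractible $W_L$-complex \cite{Davis}.

\medskip

We say that $L$ is a \emph{generalized homology $(n-1)$-sphere} if the link of every
simplex $\sigma$ of $L$, including the empty one, has the integral homology of a sphere
of dimension $n-1-|\sigma|$.

\begin{theorem}[Choi \cite{Choi}, see also \cite{AH}]\label{choi}
If $L$ is a flag generalized homology $(n-1)$-sphere, then $b_k^{(2)}(W_L)=0$ for all
$k\neq n/2$.
\end{theorem}

The following comparison does not depend on Theorem \ref{choi}.

\begin{theorem}\label{cube}
Let $G$ act properly and cocompactly by automorphisms on a locally finite CAT(0) cube
complex $Y$, and let $L_v$ be the link of a vertex $v$. Then
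$$
P(G)\preceq\sum_{v~{\rm mod}~G}\frac1{|G_v|}\,P(W_{L_v}).
$$
\end{theorem}

\begin{proof}
We use the following standard properties of $Y$, see \cite{Sageev,HW}. It is
contractible, and its vertex links are flag. Every hyperplane is embedded and separates
$Y$ into two components. Distinct edges at a vertex are dual to distinct hyperplanes,
and two such hyperplanes intersect if and only if the two edges span a square.

\medskip

Thus the hyperplanes form a wall system. The components of $Y^\cut$ correspond to the
vertices of $Y$, and the component $K$ that contains $v$ is the cubical cone on $L_v$.
By the last of the above properties, the walls whose mirrors meet $K$ correspond to the
vertices of $L_v$, and $W_K=W_{L_v}$. So $\widehat K$ is the Davis complex of $W_{L_v}$.
The group $W_{L_v}$ has index $|G_v|$ in $W_K\rtimes G_K$, and the statement follows
from Theorem \ref{main}.
\end{proof}

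For the universal cover of a compact nonpositively curved cube complex we get the
inequality $(*)$. In the case of manifolds, its right hand side vanishes outside of the
middle degree.

\begin{corollary}\label{singer.cube}
In the situation of Theorem \ref{cube}, assume that $Y$ is a homology $n$-manifold. Then
$b_k^{(2)}(G)=0$ for all $k\neq n/2$. In particular, the Singer conjecture holds for
every closed manifold with a nonpositively curved cubical structure.
\end{corollary}

\begin{proof}
The links $L_v$ are flag generalized homology $(n-1)$-spheres, so we can combine
Theorems \ref{choi} and \ref{cube}.
\end{proof}

\begin{remark}
Theorem \ref{cube} is sharp. It becomes an equality when $G=W_L$ acts on its Davis
complex, since this action is simply transitive on the vertices and all links are equal
to $L$.
\end{remark}

\section{Haken manifolds}\label{sec:haken}

In this section we apply Theorem \ref{main} repeatedly, once for each hypersurface of a
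hierarchy. As in \cite{DE}, we regard the intermediate stages as right-angled orbifolds.
We work in the PL category.

\medskip

A \emph{manifold with corners} $N$ is locally modeled on $\RR^{n-j}\times[0,\infty)^j$.
The depth of a point is the number of vanishing coordinates in the second factor, and a
\emph{facet} is the closure of a connected component of the set of points of depth one.
We always require that a point of depth $j$ lies in $j$ distinct facets. A
\emph{hypersurface} in a compact $N$ is a compact $(n-1)$-manifold with corners $F$, which
may be disconnected, together with an embedding of $F\times[-1,1]$ in $N$ under which the
depth of $(y,t)$ in $N$ equals the depth of $y$ in $F$. To \emph{cut} $N$ along $F$ is to
remove $F\times(-1,1)$. The result is a manifold with corners which has the components of
$F\times\{\pm1\}$ among its facets.

\begin{definition}\label{def:useful}
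A manifold with corners is \emph{useful} if the following hold in the universal cover of
each of its components.
\begin{enumerate}
\item Every facet is simply connected.
\item The intersection of two facets is connected or empty.
\item Three facets that meet pairwise have a common point.
\end{enumerate}
A \emph{Haken cell} is a compact contractible manifold with corners in which every family
of pairwise intersecting facets has a nonempty contractible intersection.
\end{definition}

\begin{definition}\label{def:haken}
A closed manifold $M$ is \emph{Haken} if there is a sequence $M=N_0,N_1,\ldots,N_l$ of
useful manifolds with corners such that each $N_{j+1}$ is obtained by cutting $N_j$ along a
hypersurface, and $N_l$ is a disjoint union of Haken cells. Such a sequence is called a
\emph{hierarchy}.
\end{definition}

\begin{remark}
The conditions (1)--(3) restate the notion of a useful boundary pattern from \cite{FR,DE}
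in terms of the universal cover. It is shown in \cite{DE} that the cells at the end of a
hierarchy in the sense of these papers have the intersection property required above. Thus
Definition \ref{def:haken} includes the Haken manifolds of \cite{FR}. As in \cite{DE}, the
final pieces need not be balls.
\end{remark}

Let $N$ be a compact connected manifold with corners. We denote by $N^\orb$ the orbifold
obtained by declaring all facets to be mirrors, which meet at right angles. Let
$\widetilde N$ be the universal cover of $N$. Let $W(\widetilde N)$ be the right-angled
Coxeter group generated by the facets of $\widetilde N$, where two generators commute when
the facets meet. Reflecting $\widetilde N$ in its facets gives a simply connected manifold
$U(N)$ \cite[Section 9.1]{Davis}. It is the universal cover of $N^\orb$, and
\begin{equation}\label{piorb}
\pi_1(N^\orb)=W(\widetilde N)\rtimes\pi_1(N).
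\end{equation}
We put $P(N^\orb)=P(U(N);\pi_1(N^\orb))$. For disconnected $N$ we take the sum over the
components.

\begin{lemma}\label{injective}
Let $N$ be compact, connected and useful, and let $F$ be a facet of $N$. Then the
homomorphism $\pi_1(F^\orb)\to\pi_1(N^\orb)$, induced by pushing $F$ into a collar, is
injective.
\end{lemma}

\begin{proof}
Let $\widetilde F$ be a facet of $\widetilde N$ over $F$. By (1), it is the universal cover
of $F$, and $\pi_1(F)$ is its stabilizer in $\pi_1(N)$. The facets of $\widetilde F$ are the
components of its intersections with the other facets of $\widetilde N$. By (2), they are in
bijection with the other facets of $\widetilde N$ that meet $\widetilde F$. By (3), two of
them meet if and only if the corresponding facets of $\widetilde N$ do. Hence
$W(\widetilde F)$ is the subgroup of $W(\widetilde N)$ generated by these facets, and the
lemma follows from \eqref{piorb}.
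\end{proof}

\begin{proposition}\label{step}
Let $N'$ be obtained by cutting a compact manifold with corners $N$ along a hypersurface $F$.
If $N'$ is useful, then
$$
P(N^\orb)\preceq P(N'^{\,\orb}).
$$
\end{proposition}

\begin{proof}
We may assume that $N$ is connected. Put $Y=U(N)$ and $G=\pi_1(N^\orb)$. Let $O$ be the
orbifold with underlying space $N'$ in which $F\times\{\pm1\}$ is treated as ordinary boundary
and all other facets are mirrors. Then $N^\orb$ is the union of $O$ and $F^\orb\times[-1,1]$.
We can also identify $O$ with the complement in $N'^{\,\orb}$ of an open collar of
$F\times\{\pm1\}$. By Lemma \ref{injective}, the orbifold fundamental group of each boundary
component of $O$ injects into that of the corresponding component of $N'^{\,\orb}$. So it
injects into that of the corresponding component of $O$.

\medskip

By the van Kampen theorem, $G$ is the fundamental group of a graph of groups. The vertex
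groups come from the components of $O$, the edge groups come from the components of $F^\orb$,
and the edge homomorphisms are injective. Hence the vertex groups inject into $G$. This means
that every component of the preimage of $O$ in $Y$ is simply connected.

\medskip

Triangulate $N'$ so that the facets are subcomplexes and the two copies of $F$ receive the
same triangulation. Divide $F\times[-1,1]$ into prisms over the simplices of $F$. The lift of
this cell structure makes $Y$ a $G$-complex. Each component of the preimage of $F\times\{0\}$
is a closed subset of $Y$ with a two-sided collar. Since $Y$ is simply connected, this component
separates $Y$ into two parts, and so it defines a wall. These walls form a wall system, and no
cell is crossed by two of them.

\medskip

Let $K$ be a component of $Y^\cut$. It is a component of the preimage of $O$ with collars
attached, so it is simply connected. Its mirrors are its boundary components, which are connected
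and disjoint. Thus $W_K$ is a free product of groups of order two, and $\widehat K$ consists of
copies of $K$ glued along boundary components in the pattern of a tree. So $\widehat K$ is a
simply connected manifold. The quotient orbifold of $\widehat K$ by $W_K\rtimes G_K$ is obtained
from $K/G_K$ by turning its boundary into mirrors, so it is a component of $N'^{\,\orb}$. We
conclude that $\widehat K$ is the universal cover of this component, with deck group
$W_K\rtimes G_K$. Every component of $N'$ arises from exactly one $G$-orbit of $K$, and the
statement follows from Theorem \ref{main}.
\end{proof}

For a Haken cell $D$, let $L(D)$ be the nerve of the covering of $\partial D$ by the facets. It is
a flag complex by definition.

\begin{theorem}\label{singer.haken}
Let $M$ be a closed Haken $n$-manifold, and let $D_1,\ldots,D_s$ be the cells at the end of a
hierarchy. Then
$$
\sum_kb_k^{(2)}(M)z^k\preceq\sum_{j=1}^sP(W_{L(D_j)}).
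$$
Consequently, $b_k^{(2)}(M)=0$ for all $k\neq n/2$.
\end{theorem}

\begin{proof}
The manifold $M$ has no facets, so the left hand side is $P(M^\orb)$. The relation $\preceq$ is
transitive, and Proposition \ref{step} gives $P(M^\orb)\preceq\sum_jP(D_j^\orb)$. Let $D$ be one of
the cells. By \eqref{piorb}, we have $\pi_1(D^\orb)=W_{L(D)}$. The space $D$ is contractible, and so
is the intersection of the facets in every set of pairwise commuting generators. By the criterion of
Davis \cite[Sections 8.2 and 9.1]{Davis}, this implies that $U(D)$ is contractible. Hence
$P(D^\orb)=P(W_{L(D)})$, which proves the inequality.

\medskip

In view of Theorem \ref{choi}, it remains to check that $L(D)$ is a generalized homology
$(n-1)$-sphere. For a simplex $\sigma$ of $L(D)$, let $D_\sigma$ be the intersection of the facets in
$\sigma$, with $D_\emptyset=D$. It is a compact contractible manifold of dimension $n-|\sigma|$, so
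its boundary has the homology of a sphere of dimension $n-1-|\sigma|$. This boundary is covered by
the intersections of $D_\sigma$ with the other facets. All nonempty intersections in this covering are
contractible, and its nerve is the link of $\sigma$. By the nerve theorem, the link is homotopy
equivalent to $\partial D_\sigma$.
\end{proof}

\begin{remark}
The $L^2$-Betti numbers are multiplicative in finite covers, so the vanishing also holds for virtually
Haken manifolds. Note that Corollary \ref{singer.cube} is not obtained by cutting a cubical manifold
along its hyperplanes one at a time, since they may cross themselves. It is for this reason that
Theorem \ref{main} allows all walls to be cut at once.
\end{remark}

\end{document}
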